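# Pointwise summability of noncommutative Fourier series: the endpoint $p=1$ and groups without the Haagerup property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hong, Wang and Wang proved that Fourier series on the von Neumann algebra of a countable amenable group can be summed bilaterally almost uniformly on $L_p$ for $p>1$. For groups with the ACPAP they proved this for $p\ge2$. We reach $p=1$, with a weak type $(1,1)$ maximal inequality, for both classes and for some groups with property (T). For $1<p<\infty$ we show that on any countable group summability in norm implies pointwise summability. For $p=2$ no hypothesis on the group is needed. We also give an endpoint criterion for positive definite multipliers and apply it to Fejér means on groups of polynomial growth.

## 1. Introduction

Let $\Gamma$ be a countable discrete group with left regular unitaries $u_g$. Put $M=VN(\Gamma)$ and $A=C_r^*(\Gamma)$. Let $\tau$ be the canonical trace and $L_p=L_p(M,\tau)$. The multiplier with symbol $m$ is $T_mu_g=m(g)u_g$, and $\|T_m\|$ is its norm on $M$.

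A *summation method* is a uniformly bounded sequence of finitely supported functions $m_n$ tending to $1$ pointwise. We write $T_n=T_{m_n}$.

A sequence $x_n$ converges to $x$ *almost uniformly* (a.u.) if for each $\varepsilon>0$ there is a projection $e\in M$ with $\tau(1-e)<\varepsilon$ and $\|(x_n-x)e\|\to0$. It converges *bilaterally almost uniformly* (b.a.u.) if instead $\|e(x_n-x)e\|\to0$. A method *converges on $L_p$*, in a given sense, if $T_nf\to f$ in that sense for every $f\in L_p$.

The sequence $(T_n)$ has *weak type $(1,1)$* if for all $f\in L_1$ and $\lambda>0$ there is a projection $e$ with
$$\sup_n\|eT_n(f)e\|\le\lambda,\qquad \tau(1-e)\le C\|f\|_1/\lambda .$$
It has *strong type $(p,p)$* if $\|\sup_n^+T_nf\|_p\le C\|f\|_p$. Here $\|\sup_n^+x_n\|_p$ is the infimum of $\|a\|_{2p}\sup_n\|y_n\|\,\|b\|_{2p}$ over all factorizations $x_n=ay_nb$.

### Known results

Hong, Wang and Wang [HWW] proved the following for discrete groups.

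* Amenable groups have a positive definite summation method that has strong type $(p,p)$ and converges b.a.u. on $L_p$ for all $p>1$. The convergence is a.u. for $p\ge2$.
* Groups with the almost completely positive approximation property (ACPAP) have a summation method with these maximal and convergence properties for $p\ge2$. Suitable partial sums also converge a.u. on $L_2$. The ACPAP implies the Haagerup property and weak amenability with constant $1$.
* On finitely generated 2-step nilpotent groups, the Fejér means along all word balls have strong type $(p,p)$ for $p>3/2$. For higher step, only sparse subsequences were treated.

Wang, Xia and Yao [WXY] gave a new proof for amenable groups and extended the convergence to $L\log^2L$. This is the best result I know for general amenable groups.

Convergence on $L_1$ was known in special situations. A remark in [HWW] covers groups with rapid decay for a conditionally negative length. Hong, L. Wang, X. Wang and Xu [HWWX] cover multipliers transferred from convolutions on $\mathbb R^d$. On the circle, subsequences of approximate identities were studied by Kostyukovsky and Olevskii [KO].

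### New results

**Theorem A.** *Let $\Gamma$ be a countable group.*

1. *Suppose that $\Gamma$ has a summation method with $\limsup\|T_n\|\le1$, or that $\Gamma$ is $M_3$-weakly amenable. Then $\Gamma$ has a summation method that has weak type $(1,1)$, has strong type $(p,p)$ for all $1<p<\infty$, and converges b.a.u. on $L_1$. If $\Gamma$ is amenable, every positive definite summation method has a subsequence with these properties.*
2. *Let $1<p<\infty$. If some summation method converges in norm on $L_p$, then some summation method has strong type $(p,p)$ and converges b.a.u. on $L_p$. If $\Gamma$ has the Haagerup–Kraus approximation property (AP), one method does this for all $1<p<\infty$.*
3. *Every summation method on $\Gamma$ has a subsequence that has strong type $(2,2)$ and converges a.u. on $L_2$.*
4. *If $\Gamma$ is not virtually abelian, then for every summation method there is $f\in\bigcap_{1\le p<2}L_p$ such that $T_nf$ does not converge a.u.*

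The two approximation properties are recalled in Sections 4 and 5.

Part 1 covers all weakly amenable groups with constant $1$. So it extends the amenable case of [HWW] from $p>1$ to $p\ge1$, and the ACPAP case from $p\ge2$ to $p\ge1$. Lattices in rank one simple Lie groups with finite centre are $M_3$-weakly amenable [V]. Part 1 therefore also covers lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, which have property (T).

Part 2 covers all hyperbolic groups [Oz] and groups such as $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)$ [HK]. Its norm convergence hypothesis is necessary, since strong type $(p,p)$ implies norm convergence.

Part 3 applies to the partial sums along any exhaustion of any countable group by finite sets, including $\mathrm{SL}_3(\mathbb Z)$. It also shows that the methods in parts 1 and 2 can be chosen to converge a.u. for $p\ge2$. Part 4 shows that this threshold is sharp.

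The next theorem is quantitative and needs no passage to a subsequence.

**Theorem B.** *Let $m_n$ be real positive definite functions on $\Gamma$ with $m_n(1)=1$. Suppose that*
$$\|T_{(1-m_n)m_k}\|\le\omega(n-k)\quad(n>k),\qquad \kappa:=1+6\sum_{j\ge1}j^5\omega(j)<\infty .$$
*Then $(T_n)$ has weak type $(1,1)$ with constant at most $C\kappa$, where $C$ is absolute.*

This is an endpoint counterpart of Criterion 2 of [HWW]. The hypotheses of that criterion give $\sup_g|(1-m_n)m_k|(g)\lesssim2^{k-n}$. Theorem B asks for decay in the multiplier norm, so it does not contain Criterion 2.

**Theorem C.** *Let $\Gamma$ have polynomial growth, and let $B_N$ be the balls for a finite symmetric generating set. Let $F_N$ be the multiplier with symbol $|B_N\cap gB_N|/|B_N|$. Then $(F_N)_{N\ge1}$ has strong type $(p,p)$ and converges b.a.u. on $L_p$ for every $1<p<\infty$. The sequence $(F_{2^j})$ has weak type $(1,1)$ and converges b.a.u. on $L_1$.*

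I do not know whether Theorem A(1) holds for all weakly amenable groups, or whether the full sequence $(F_N)$ always has weak type $(1,1)$. Quantum groups are not treated here.

## 2. Preliminaries

Put $\check m(g)=m(g^{-1})$ and $\check T_m=T_{\check m}$. Then $\tau(T_m(x)y)=\tau(x\check T_m(y))$. The anti-automorphism $u_g\mapsto u_{g^{-1}}$ intertwines $T_m$ and $\check T_m$. Duality and interpolation therefore give
$$\|\check T_m\|_{p\to p}=\|T_m\|_{p\to p}=\|T_m\|_{p'\to p'}\le\|T_m\|.$$
If $m$ is positive definite, then $T_m$ is completely positive with norm $m(1)$. If $m(gh)=\langle\alpha(g),\gamma(h)\rangle$ for Hilbert space valued maps $\alpha,\gamma$, then $\|T_m\|\le\sup\|\alpha\|\sup\|\gamma\|$ [BF].

We use three published results.

**(F1)** (Junge [J].) For $1<p<\infty$ there is $D_p$ such that every finite martingale $x_0,\dots,x_r$ in a tracial noncommutative $L_p$-space satisfies $\|\sup_j^+x_j\|_p\le D_p\|x_r\|_p$.

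**(F2)** (Junge–Xu [JX, §§2–3].)

* The maximal norms form a complex interpolation scale for $1\le p\le\infty$.
* The maximal norm of a family is the supremum over its finite subfamilies. For a selfadjoint family it equals $\inf\{\|a\|_p:-a\le x_n\le a\text{ for all }n\}$.
* A sequence of positive maps that is uniformly bounded on $M$ and has weak type $(1,1)$ has strong type $(p,p)$ for $1<p<\infty$. The constant depends only on $p$ and the two given bounds.

**(F3)** (Ky Fan [F].) Let $\mathcal C$ be a convex set of bounded upper semicontinuous real functions on a compact Hausdorff space $K$. Then
$$\inf_{\phi\in\mathcal C}\max_K\phi=\max_\mu\inf_{\phi\in\mathcal C}\int\phi\,d\mu,$$
where $\mu$ runs over the Radon probability measures on $K$.

Weak type $(1,1)$ need only be checked for $f\ge0$, since a general $f$ splits into four positive parts.

**The Banach principle.** Suppose $m_n\to1$ pointwise. Then weak type $(1,1)$ implies b.a.u. convergence on $L_1$, and strong type $(p,p)$ implies it on $L_p$.

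To see this, choose Fourier polynomials $f_k$ with $\|f-f_k\|_p\le4^{-k}$. The maximal inequality and Chebyshev's inequality give projections $e_k$ with
$$\tau(1-e_k)\le C2^{-k},\qquad \sup_n\|e_k(T_n-I)(f-f_k)e_k\|\le2^{1-k}.$$
Since $\|T_nf_k-f_k\|\to0$ for each $k$, the projection $\bigwedge_{k\ge k_0}e_k$ works for large $k_0$. In the same way, a one-sided weak type inequality gives a.u. convergence.

The following lemma replaces Cuculescu's decreasing projections [C] by contractions.

**Lemma 1.** *Let $x_n\in L_1$, $\lambda>0$, and $a_n\in M$ with $a_0=1$. Put*
$$h_n=a_{n-1}^*a_{n-1}-a_n^*a_n,\qquad z_n=a_{n-1}x_na_{n-1}^*,\qquad r_n=1_{(\lambda,\infty)}(|z_n|).$$
*If $h_n\ge0$ for all $n\ge1$, then $\sum h_n\le1$, and there is a projection $e$ with*
$$\sup_n\|ex_ne\|\le2\lambda,\qquad\tau(1-e)\le\sum_n\big(2\tau(h_n)+\tau(r_n)\big).$$

*Proof.* The sum $h=\sum h_n$ telescopes, so $h\le1$. Let $e_0=1_{[0,1/2]}(h)$. Then $\tau(1-e_0)\le2\tau(h)$ and
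$$e_0\le2(1-h)\le2a_{n-1}^*a_{n-1}.$$
Hence $e_0=c_na_{n-1}$ for some $c_n\in M$ with $\|c_n\|\le\sqrt2$.

For $n\ge1$ let $e_n$ be the projection onto $\ker(r_nc_n^*)$. Then $1-e_n$ is equivalent to a subprojection of $r_n$, so $\tau(1-e_n)\le\tau(r_n)$. Put $e=\bigwedge_{n\ge0}e_n$. Then
$$ex_ne=ec_nz_nc_n^*e=ec_nz_n(1-r_n)c_n^*e,$$
which has norm at most $2\lambda$. ∎

## 3. Proof of Theorem B

Take Stinespring dilations $T_n(x)=V_n^*\pi_n(x)V_n$, with $V_n$ an isometry. Put $\partial_nx=\pi_n(x)V_n-V_nx$. Then $\partial_n1=0$ and
$$\partial_n(xy)=\pi_n(x)\,\partial_ny+(\partial_nx)\,y. \tag{3.1}$$
Define
$$G_n(x)=(\partial_nx)^*\partial_nx=T_n(x^*x)-T_n(x)^*x-x^*T_n(x)+x^*x .$$
The map $G_n$ is operator convex, homogeneous of degree two, and continuous from $L_2$ to $L_1$.

**Lemma 2.** *For each $k$ there is a factorization $T_k=R_kU_k$ into multipliers such that:*

* *$R_k$ is unital, completely positive and trace preserving;*
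* *$U_k$ preserves adjoints and $\|U_k\|\le\kappa$;*
* *for $0\le y\le1$,*
$$\sum_{n>k}(n-k)^2\,G_n(R_ky)\le R_ky. \tag{3.2}$$

*Proof.* We use the Bakry–Émery argument for the reverse Poincaré inequality. For the gradient condition (3.3) on group algebras, see also [JM]. Fix $N>k$ and put
$$\mathcal L=\sum_{k<n\le N}(n-k)^2(I-T_n),\qquad G=\sum_{k<n\le N}(n-k)^2G_n,\qquad P_t=e^{-t\mathcal L}.$$
Then $G(x)=\mathcal L(x)^*x+x^*\mathcal L(x)-\mathcal L(x^*x)$. The symbol $\phi_t$ of $P_t$ is real and positive definite, with $\phi_t(1)=1$.

For a polynomial $x=\sum\alpha_gu_g$ we have $G(x)=\sum\bar\alpha_g\alpha_hK(g,h)u_g^*u_h$, where
$$K(g,h)=\sum_{k<n\le N}(n-k)^2\big(m_n(g^{-1}h)-m_n(g)-m_n(h)+1\big)$$
is a positive semidefinite kernel. Thus
$$P_tG(x)-G(P_tx)=\sum_{g,h}\bar\alpha_g\alpha_hK(g,h)\big[\phi_t(g^{-1}h)-\phi_t(g)\phi_t(h)\big]u_g^*u_h .$$
The bracket is also a positive semidefinite kernel. By Schur's product theorem and $L_2$-approximation,
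$$G(P_tx)\le P_tG(x)\qquad(x\in M). \tag{3.3}$$

Let $0\le y\le1$. Differentiating $s\mapsto P_s((P_{t-s}y)^2)$ and using (3.3) gives
$$P_ty\ge P_t(y^2)-(P_ty)^2=\int_0^tP_sG(P_{t-s}y)\,ds\ge t\,G(P_ty).$$
Put $R=(I+\mathcal L)^{-2}=\int_0^\infty tP_t\,e^{-t}dt$. Convexity, applied with the probability measure $e^{-t}dt$, gives
$$G(Ry)\le\int_0^\infty t^2G(P_ty)\,e^{-t}dt\le Ry .$$

Put $U=(I+\mathcal L)^2T_k$, so that $T_k=RU$. Multipliers commute and $\|I-T_n\|\le2$. Hence
$$\|U\|\le1+2\sum_jj^2\omega(j)+2\sum_{i,j}i^2j^2\omega(\max(i,j))\le\kappa .$$

Now let $N\to\infty$. The series defining $U$ converges in norm to a multiplier $U_k$. The symbols of $R$ decrease pointwise to a positive definite function, so $R$ converges strongly on $L_2$ to a multiplier $R_k$. All the asserted properties pass to the limit. ∎

*Proof of Theorem B.* Let $f\ge0$, $\lambda>0$ and $x_n=T_nf$. With $z_n,r_n$ as in Lemma 1, define recursively $a_0=1$ and
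$$v_n=\kappa^{-1}R_n\big(|U_nr_n|\big),\qquad b_n=1-v_n,\qquad a_n=b_na_{n-1}.$$
By Lemma 2,
$$0\le v_n\le1,\qquad \tau(v_n)\le\tau(r_n),\qquad T_nr_n\le\kappa v_n .$$
Since $v_n\le1-b_n^2\le2v_n$, we also have
$$0\le a_{n-1}^*v_na_{n-1}\le h_n,\qquad\tau(h_n)\le2\tau(r_n). \tag{3.4}$$

Use $\pi_n(a)V_n=V_na+\partial_na$ and $|X+Y|^2\le2|X|^2+2|Y|^2$. This gives
$$\begin{aligned}T_n(a_{n-1}^*r_na_{n-1})&=\big|\pi_n(r_n)(V_na_{n-1}+\partial_na_{n-1})\big|^2\\&\le2a_{n-1}^*T_n(r_n)a_{n-1}+2G_n(a_{n-1})\\&\le2\kappa h_n+2G_n(a_{n-1}).\end{aligned} \tag{3.5}$$

By (3.1),
$$\partial_na_{n-1}=-\sum_{k<n}\pi_n(b_{n-1}\cdots b_{k+1})\,(\partial_nv_k)\,a_{k-1}.$$
The $b_j$ are contractions and $\sum j^{-2}\le2$. So the operator Cauchy–Schwarz inequality gives
$$G_n(a_{n-1})\le2\sum_{k<n}(n-k)^2\,a_{k-1}^*G_n(v_k)a_{k-1}.$$
Sum over $n$, and apply (3.2) with $y=\kappa^{-1}|U_kr_k|$ and then (3.4):
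$$\sum_nG_n(a_{n-1})\le2\sum_ka_{k-1}^*v_ka_{k-1}\le2 .$$

A real positive definite function is symmetric, so $\check T_n=T_n$. Therefore (3.5) yields
$$\lambda\sum_n\tau(r_n)\le\sum_n\tau(z_nr_n)=\sum_n\tau\big(f\,T_n(a_{n-1}^*r_na_{n-1})\big)\le(2\kappa+4)\|f\|_1 .$$
Lemma 1 and (3.4) give a projection $e$ with $\sup_n\|eT_n(f)e\|\le2\lambda$ and $\tau(1-e)\le5(2\kappa+4)\|f\|_1/\lambda$. ∎

## 4. The endpoint without positivity

Call a summation method *local* if $\sup_n\|T_n\|<\infty$ and, for each positive $a\in A$,
$$\theta_n(a):=\sup_{\|f\|_1\le1}\|T_n(afa)-aT_n(f)a\|_1\longrightarrow0 .$$
The functions $\theta_n$ are uniformly Lipschitz on bounded sets. So this convergence is uniform on norm-compact sets.

**Proposition 3.** *Every local summation method has a subsequence of weak type $(1,1)$.*

*Proof.* Let $\kappa=\sup\|T_n\|$. Let $Y_n$ be the norm closure of
$$\{\kappa^{-1}|\operatorname{Re}\check T_ny|:\ y\in M,\ \|y\|\le1\}.$$
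Since $m_n$ is finitely supported, $Y_n$ is a compact set of positive contractions in $A$.

We first choose the subsequence. Put $W_0=\{1\}$. Given a compact set $W_{k-1}$ of positive contractions in $A$, choose $n_k>n_{k-1}$ with $\theta_{n_k}\le2^{-k}$ on $W_{k-1}$. Then put
$$W_k=\{(a(1-v)a)^{1/2}:\ a\in W_{k-1},\ v\in Y_{n_k}\}.$$
This is again a compact set of positive contractions in $A$.

Now let $f\ge0$, $\lambda>0$ and $x_k=T_{n_k}f$. Start with $a_0=1$. Given $a_{k-1}\in W_{k-1}$, take $z_k,r_k$ as in Lemma 1, and let $z_k=w_k|z_k|$ be the polar decomposition. Put
$$y_k=r_kw_k^*,\qquad v_k=\kappa^{-1}|\operatorname{Re}\check T_{n_k}y_k|,\qquad a_k=\big(a_{k-1}(1-v_k)a_{k-1}\big)^{1/2}\in W_k .$$
Then $h_k=a_{k-1}v_ka_{k-1}\ge0$ and $\tau(h_k)\le\|y_k\|_1\le\tau(r_k)$. Moreover,
$$\begin{aligned}\lambda\tau(r_k)\le\tau(z_ky_k)&\le\operatorname{Re}\tau\big(T_{n_k}(a_{k-1}fa_{k-1})\,y_k\big)+2^{-k}\|f\|_1\\&=\tau\big(a_{k-1}fa_{k-1}\operatorname{Re}\check T_{n_k}y_k\big)+2^{-k}\|f\|_1\\&\le\kappa\,\tau(fh_k)+2^{-k}\|f\|_1 .\end{aligned}$$
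Summing gives $\lambda\sum\tau(r_k)\le(\kappa+1)\|f\|_1$. Apply Lemma 1. ∎

Pisier's norm $\|m\|_{M_3}$ is the infimum of $\sup\|\alpha\|\sup\|\beta\|\sup\|\xi\|$ over all factorizations
$$m(g_1g_2g_3)=\langle\alpha(g_1),\beta(g_2)\xi(g_3)\rangle .$$
Here $\alpha$ and $\xi$ take values in Hilbert spaces, and $\beta$ takes values in the bounded operators between them. This norm dominates $\|T_m\|$. Both norms are invariant under left and right translations and under $m\mapsto\check m$. The group is *$M_3$-weakly amenable* if it has a summation method bounded in the $M_3$-norm; see [V].

**Lemma 4.** *(i) A summation method with $\limsup\|T_n\|\le1$ is local. (ii) Every $M_3$-weakly amenable group has a local summation method.*

*Proof.* (i) This is the usual Jordan multiplicative domain argument. The maps $\check T_n$ induce a contraction $\Phi$ on the $C^*$-algebra $\ell_\infty(M)/c_0(M)$. It fixes the constant sequences from $A$. In particular it is unital, and hence positive.

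Let $a\in A$ and $x\in\ell_\infty(M)/c_0(M)$ be selfadjoint. Kadison's inequality gives $\Phi((a+tx)^2)\ge(a+t\Phi x)^2$ for all real $t$. The constant terms agree, so the terms linear in $t$ agree. That is, $\Phi$ commutes with $D_a:x\mapsto ax+xa$.

Since $2axa=(D_a^2-D_{a^2})x$, we get $\Phi(axa)=a\Phi(x)a$ for all $x$. This means
$$\sup_{\|x\|\le1}\|\check T_n(axa)-a\check T_n(x)a\|\to0.$$
By duality, this supremum equals $\theta_n(a)$.

(ii) Fix a finite symmetric set $F\ni1$, an integer $\ell\ge1$, and a finitely supported $m$ with $\|m\|_{M_3}<C$. Take a factorization with $\sup\|\xi\|\le1$ and $\sup\|\alpha\|\sup\|\beta\|\le C$.

Let $X_k=t_1\cdots t_k$, where the $t_i$ are independent and uniform on $F$. Put $\xi_k(y)=\mathbb E\,\xi(yX_k)$. Then $(\xi_{\ell-j}(X_j))_{0\le j\le\ell}$ is a martingale in the unit ball of a Hilbert space. One of its increments has mean square at most $1/\ell$. So there are $k<\ell$ and $y\in\Gamma$ with
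$$\frac1{|F|}\sum_{t\in F}\|\xi_k(yt)-\xi_{k+1}(y)\|^2\le\frac1\ell .$$
Since $1\in F$, this gives $\|\xi_k(yt)-\xi_k(y)\|\le2\sqrt{|F|/\ell}$ for all $t\in F$.

Put $m'(g)=\mathbb E\,m(gX_k)$. Then
$$m'(g_1g_2yt)-m'(g_1g_2y)=\big\langle\alpha(g_1),\beta(g_2)(\xi_k(yt)-\xi_k(y))\big\rangle .$$
By translation invariance of the multiplier norm,
$$\|T_{m'(\cdot\,t)}-T_{m'}\|\le2C\sqrt{|F|/\ell}\qquad(t\in F).$$

We still have $\|m'\|_{M_3}<C$, so we can repeat the argument on the left. Averaging left translates preserves the estimate just proved. We obtain a convex combination $m''$ of translates $m(z\cdot z')$, with $z,z'\in F^\ell$, such that
$$\|T_{m''(s\,\cdot\,t)}-T_{m''}\|\le4C\sqrt{|F|/\ell}\qquad(s,t\in F).$$

Let $F=F_n$ exhaust $\Gamma$ and take $\ell=n|F_n|$. Choose $m$ from the given method so that $|m-1|\le1/n$ on $F_n^{2\ell+1}$. The resulting functions $m_n''$ form a summation method with multiplier norms at most $C$. The identity $T_m(u_sfu_t)=u_sT_{m(s\cdot t)}(f)u_t$ shows that, for this method, $\theta_n(a)\to0$ for polynomials $a$. By density this holds for all $a\in A$. ∎

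## 5. From norm convergence to maximal inequalities

We transfer Doob's inequality to convex combinations of multipliers by Burkholder's method [B]. The multipliers need not be positive.

**Proposition 5.** *Let $J\subset(1,\infty)$ be countable. Let $(m_n)$ be a summation method with $\sup_n\|T_n\|_{p\to p}<\infty$ for each $p\in J$. Then there are $S_n\in\operatorname{conv}\{T_k:k\ge n\}$ such that $(S_n)$ has strong type $(p,p)$ for every $p\in J$.*

*Proof.* **Step 1: a Bellman function.** Fix $p\in J$ and put $C=D_p+1$. For a finite tuple $\mathbf x$ in $L_p$ write $\mathcal N(\mathbf x)=\|\sup_i^+x_i\|_p$, with $\mathcal N(\emptyset)=0$. This is a norm on tuples of a given length. It depends only on the set of entries, increases with that set, and satisfies $\mathcal N(\mathbf x,\mathbf y)\le\mathcal N(\mathbf x)+\mathcal N(\mathbf y)$.

Let $Z=(Z_0,\dots,Z_r)$ be an $L_p$-valued martingale on a finite probability space $\Omega$. Apply (F1) in $\ell_\infty(\Omega)\otimes M$. Evaluating a factorization at each point of $\Omega$ and using Cauchy–Schwarz gives
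$$\mathbb E\,\mathcal N(Z)^p\le D_p^p\,\mathbb E\|Z_r\|_p^p. \tag{5.1}$$
For $x\in L_p$ define
$$\mathcal B(\mathbf x;x)=\sup_Z\ \mathbb E\big[\mathcal N(\mathbf x,Z)^p-C^p\|Z_r\|_p^p\big],$$
where $Z$ runs over all such martingales, of any length, with $Z_0=x$. This function has three properties.

(a) We have
$$\mathcal B(\emptyset;x)\le0,\qquad \mathcal B(\mathbf x;x)\ge\mathcal N(\mathbf x)^p-C^p\|x\|_p^p,\qquad \mathcal B(\mathbf x,x;x)=\mathcal B(\mathbf x;x).$$
These follow from (5.1), from the constant martingale, and from $Z_0=x$, respectively.

(b) For tuples of fixed length, $\mathcal B$ is finite and Lipschitz on bounded sets. Indeed, put $t=(\mathbb E\|Z_r\|_p^p)^{1/p}$. The expectation defining $\mathcal B$ is at most $(\mathcal N(\mathbf x)+D_pt)^p-C^pt^p$, which tends to $-\infty$ as $t\to\infty$. By the lower bound in (a), on a bounded set we may restrict to martingales with $t$ bounded. Now replace $(\mathbf x,x,Z)$ by $(\mathbf x',x',Z+x'-x)$. Both $t$ and $(\mathbb E\,\mathcal N(\mathbf x,Z)^p)^{1/p}$ are bounded, and each changes by at most $\sum_i\|x_i-x_i'\|_p+\|x-x'\|_p$.

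(c) $\mathcal B$ is convex in $\mathbf x$ and concave in $x$. Convexity is clear. For concavity, let $x=sx'+(1-s)x''$. Take a martingale that first moves from $x$ to $x'$ or $x''$, with probabilities $s$ and $1-s$, and then follows a nearly optimal martingale from that point. The extra entry $x$ can only increase $\mathcal N$.

**Step 2: the induction.** Enumerate $J$ as $p_1,p_2,\dots$, allowing repetitions. Let $\mathcal B_i$ be the function for $p_i$, and let $K_i$ be the unit ball of $L_{p_i}$ with its compact weak topology. We choose $S_n$ so that
$$\mathcal B_i(S_ix,\dots,S_nx;x)\le1-2^{-n}\qquad(i\le n,\ x\in K_i). \tag{5.2}$$

Suppose $S_1,\dots,S_{n-1}$ have been chosen. On the disjoint union $K$ of $K_1,\dots,K_n$ define
$$\phi_k(x)=\mathcal B_i(S_ix,\dots,S_{n-1}x,T_kx;x)\qquad(x\in K_i,\ k\ge n).$$
These functions are uniformly bounded by (b).

They are also upper semicontinuous. The operators involved have finite rank, so the tuple is a weak-to-norm continuous function of $x$. In its last variable $\mathcal B_i$ is concave and norm continuous, hence weakly upper semicontinuous. Property (b) lets us combine these two facts.

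We have $T_kx\to x$ in norm. By (a), (b) and the induction hypothesis,
$$\phi_k(x)\longrightarrow\mathcal B_i(S_ix,\dots,S_{n-1}x;x)\le1-2^{1-n}.$$
For $i=n$ the tuple on the right is empty, and the bound comes from (a).

Dominated convergence and (F3) now give a convex combination with $\sum c_k\phi_k\le1-2^{-n}$ on $K$. By convexity in $\mathbf x$, the operator $S_n=\sum c_kT_k$ satisfies (5.2).

Finally, (5.2) and (a) bound $\mathcal N(S_ix,\dots,S_nx)$ uniformly in $n$ and $x\in K_i$. The finitely many operators $S_1,\dots,S_{i-1}$ only change the constant. ∎

The completely bounded multipliers of $\Gamma$ form the dual of a Banach space $Q$, the norm closure of the finitely supported functionals. The group has the *AP* if $1$ lies in the weak* closure of the finitely supported functions [HK]. The next lemma is a variant of a result of Junge and Ruan [JR].

**Lemma 6.** *A group with the AP has a summation method that is uniformly bounded on $L_p$ for each $1<p<\infty$.*

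*Proof.* Fix $1<p<\infty$ and a finite set $F$. Let $\mathcal C$ be the convex set of finitely supported $m$ with $m=1$ on $F$. Correcting an approximating net on $F$ shows that $1$ lies in the weak* closure of $\mathcal C$.

Put $\rho_{x,y}(m)=\tau(T_m(x)y)$. Since polynomials are dense, this defines a contractive bilinear map $L_p\times L_{p'}\to Q$. Let $K$ be the product of the two unit balls with their weak topologies. For $m\in\mathcal C$, the function $\operatorname{Re}\rho_{x,y}(m)$ is continuous on $K$, with maximum $\|T_m\|_{p\to p}$.

By separability, the weak and norm Borel sets of $K$ coincide. So for each Radon probability measure $\mu$ on $K$, the Bochner integral $\int\rho_{x,y}\,d\mu$ exists in $Q$. Therefore
$$\inf_{m\in\mathcal C}\int\operatorname{Re}\rho_{x,y}(m)\,d\mu\le\int\operatorname{Re}\tau(xy)\,d\mu\le1 .$$
By (F3), some $m\in\mathcal C$ has $\|T_m\|_{p\to p}\le2$.

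Apply this with $p=n+1$ and sets $F_n$ exhausting $\Gamma$. Duality and interpolation give $\|T_n\|_{q\to q}\le2$ for $1+1/n\le q\le n+1$. In particular $|m_n|\le2$. ∎

*Proof of Theorem A(1).* By Lemma 4 there is a local method. Apply Proposition 5 with $J=\mathbb Q\cap(1,\infty)$ and interpolate. The resulting method has strong type $(p,p)$ for all $1<p<\infty$. It is still local, because it consists of convex combinations of tails of a local method. Now apply Proposition 3 and the Banach principle.

If the $m_n$ are positive definite, then $\|T_n\|=m_n(1)\to1$. Lemma 4(i) and Proposition 3 give a subsequence of weak type $(1,1)$, and (F2) gives the strong types. ∎

*Proof of Theorem A(2).* Norm convergence implies $\sup_n\|T_n\|_{p\to p}<\infty$. Apply Proposition 5 with $J=\{p\}$, and then the Banach principle. Under the AP, start from Lemma 6, take $J=\mathbb Q\cap(1,\infty)$, and interpolate. ∎

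## 6. One-sided convergence

Theorem A(3) is a noncommutative form of the Marcinkiewicz–Menshov theorem on subsequences of partial sums of orthogonal series.

**Lemma 7.** *There are finite sets $E_1\subset E_2\subset\cdots$ exhausting $\Gamma$ with the following property. Let $P_k=T_{1_{E_k}}$. For $\|f\|_2\le1$ and $\lambda>0$ there is a projection $e$ with*
$$\sup_k\|(P_kf)e\|^2\le2\lambda,\qquad\tau(1-e)\le30/\lambda .$$
*Consequently $P_kf\to f$ a.u. for every $f\in L_2$.*

*Proof.* For $\lambda<1$ take $e=0$, so assume $\lambda\ge1$. Fix a continuous $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. With $f_k=P_kf$ and $a_0=1$, define
$$z_k=a_{k-1}|f_k|^2a_{k-1},\quad s_k=\chi(z_k/\lambda),\quad h_k=a_{k-1}s_ka_{k-1},\quad a_k=(a_{k-1}^2-h_k)^{1/2}.$$

Start with $E_1=\{1\}$, and suppose $E_1,\dots,E_k$ have been chosen. The element $f_kh_k$ is a norm-continuous function of $(f_1,\dots,f_k,1/\lambda)\in M^k\times[0,1]$. These data lie in a bounded subset of a finite-dimensional space. So, as $f$ and $\lambda$ vary, $f_kh_k$ stays in a compact subset of $L_2$. We can therefore choose a finite $E_{k+1}\supset E_k$, containing the $k$-th element of $\Gamma$, with
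$$\|(I-P_{k+1})(f_kh_k)\|_2\le2^{-k-1}\qquad\text{for all }\|f\|_2\le1,\ \lambda\ge1 .$$

Put $t_k=\tau(z_ks_k)=\tau(f_k^*f_kh_k)=\|f_kh_k^{1/2}\|_2^2$ and $d_k=f_{k+1}-f_k$. Substitute $f_k=f-d_k-(I-P_{k+1})f$ in the factor $f_k^*$. This gives
$$t_k\le\|(f-d_k)h_k^{1/2}\|_2\,t_k^{1/2}+2^{-k-1}.$$
Hence $t_k\le2\tau(|f|^2h_k)+2\|d_k\|_2^2+2^{-k}$, and so $\sum t_k\le5$.

Apply Lemma 1 with $x_k=|f_k|^2$. Both $\tau(h_k)$ and $\tau(r_k)$ are at most $\tau(s_k)\le2t_k/\lambda$, which gives the stated bounds. The Banach principle gives the convergence. ∎

We also need two elementary facts:
$$\Big\|{\sup_k}^+y_k\Big\|_2\le2\Big(\sum_k\|y_k\|_2^2\Big)^{1/2},\quad\text{and }y_k\to0\text{ a.u. if this sum is finite.} \tag{6.1}$$
For the first, split into real and imaginary parts and use $\pm y_k\le(\sum_jy_j^2)^{1/2}$ for selfadjoint $y_j$. For the second, choose $\varepsilon_k\to0$ with $\sum\|y_k\|_2^2/\varepsilon_k^2<\infty$, and take $e=\bigwedge_{k\ge k_0}1_{[0,\varepsilon_k]}(|y_k|)$.

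*Proof of Theorem A(3).* Let $(m_n)$ and $(m_n')$ be any two summation methods. Choose increasing indices $n_k,l_k$ so that $m_{n_k}$ and $m'_{l_k}$ are within $2^{-k}$ of $1$ on the supports of all previously chosen functions.

Fix $g$, and consider the first $k$ at which $g$ belongs to one of the two supports. Earlier differences vanish at $g$, and later ones are at most $2^{1-k}$. Hence
$$\sup_g\sum_k|m_{n_k}(g)-m'_{l_k}(g)|^2<\infty .$$
By Plancherel's theorem and (6.1), strong type $(2,2)$ passes from $(m_n')$ to $(m_{n_k})$. So does a.u. convergence on $L_2$.

Apply this first with $(m'_n)$ given by Proposition 5 for $J=\{2\}$. Then apply it to the resulting subsequence, with $(m'_n)$ given by Lemma 7. ∎

Hong and Ricard [HR] found the failure of a.u. convergence below $p=2$ for martingales. The next argument produces it for every summation method.

*Proof of Theorem A(4).* Since $\Gamma$ is not virtually abelian, $M$ is not of type I [K]. So $zM$ is of type $\mathrm{II}_1$ for some central projection $z\ne0$. For each $i\ge1$ write $zM=M_{2^i}(\mathbb C)\otimes N_i$, with matrix units $e^i_{jl}$. The diffuse algebra $N_i$ contains a weak* null sequence of unitaries.

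List the pairs $(i,j)$ with $1\le j\le2^i$ in lexicographic order. For the $k$-th pair put $d_k=e^i_{1j}\otimes w_k$, where $w_k\in N_i$ is a unitary to be chosen. Put $s_k=d_1+\dots+d_k$. Each $T_n$ is normal and has finite rank. So we can choose $w_1,n_1,w_2,n_2,\dots$ in turn, with $n_k$ increasing, such that
$$\|T_{n_l}d_k\|\le2^{-k}\quad(l<k),\qquad\|T_{n_k}s_k-s_k\|_2\le2^{-k}.$$

Any sum $b$ of distinct terms $d_k$ with the same $i$ satisfies $bb^*\le2^ie^i_{11}$. Thus $\|b\|_p\le2^{i(1/2-1/p)}$, and $f=\sum d_k$ converges in $L_p$ for all $1\le p<2$.

By construction $\|T_{n_k}f-s_k\|_2\le2^{1-k}$. If $T_nf$ converged a.u., then by (6.1) so would $s_k$, and hence $d_k\to0$ a.u. But for any projection $e$,
$$\|d_ke\|^2=\|e^i_{jj}\,e\,e^i_{jj}\|\ge2^i\,\tau(e^i_{jj}e)/\tau(z).$$
For each $i$, the average of the right side over $j$ is $\tau(ze)/\tau(z)$. This is at least $1/2$ when $\tau(1-e)\le\tau(z)/2$. So $d_k$ does not tend to $0$ a.u. ∎

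## 7. Fejér means: proof of Theorem C

For a finite symmetric set $E\subset\Gamma$ put
$$\varphi_E(g)=|E\cap gE|=\langle u_g1_E,1_E\rangle=\sum_x1_E(x)1_E(xg).$$
This function is real and positive definite, and $\|T_{\varphi_E}\|=|E|$.

**Lemma 8.** *If $m$ is real and positive definite with $m(1)=1$, then $\|T_{(1-m)\varphi_E}\|\le4|E|\max_E(1-m)$.*

*Proof.* Write $m(g)=\langle\pi(g)\eta,\eta\rangle$ with $\pi$ an orthogonal representation, and put $c(x)=\pi(x)\eta-\eta$. Then $2(1-m(g))=\|c(xg)-c(x)\|^2$ for every $x$. Hence
$$2(1-m(g))\varphi_E(g)=\sum_x1_E(x)1_E(xg)\big(\|c(x)\|^2+\|c(xg)\|^2-2\langle c(x),c(xg)\rangle\big).$$
Each of the three terms is a coefficient of a multiple of the right regular representation. Their multiplier norms add up to at most $4|E|\max_E\|c\|^2=8|E|\max_E(1-m)$. ∎

We may assume that $\Gamma$ is infinite. By the theorems of Gromov and Bass–Guivarc'h, $|B_N|\asymp N^d$ for some $d\ge1$. Put $B_N=\emptyset$ for $N<0$. Constants below may depend on the generating set.

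**Step 1: annuli.** There is $\delta\in(0,1]$ such that
$$|B_N\setminus B_{N-r}|\le C(r/R)^\delta R^d\qquad(0\le N\le R,\ \ r,R\ge1). \tag{7.1}$$
We recall the argument of [CM, T]. Let $4r\le N$. Take a maximal subset $Z$ of the sphere of radius $N-2r$ whose points are at mutual distance greater than $2r$. The balls $zB_r$, $z\in Z$, are disjoint and lie in $B_{N-r}\setminus B_{N-4r}$. The balls $zB_{4r}$ cover $B_N\setminus B_{N-r}$. Hence $|B_N\setminus B_{N-r}|\le C|B_{N-r}\setminus B_{N-4r}|$, that is,
$$|B_N\setminus B_{N-r}|\le\tfrac{C}{1+C}\,|B_N\setminus B_{N-4r}|.$$
Iterating gives the bound $C(r/N)^\delta N^d$ for $N\ge1$. This implies (7.1) because $\delta\le d$. In particular, the Fejér symbols tend to $1$ pointwise.

**Step 2: lacunary families.** For $0\le s\le j$ and $0\le i<2^s$ put
$$E_{j,s,i}=\{g:\ i2^{j-s}<|g|\le(i+1)2^{j-s}\},$$
with the identity added when $i=0$. For fixed $j$ and $s$, these symmetric sets partition $B_{2^j}$. Put
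$$\psi_{j,s,i}=\varphi_{E_{j,s,i}}/|B_{2^j}|,\qquad\psi_{j,s}=\sum_i\psi_{j,s,i}.$$
Then $\psi_{j,s}$ is real and positive definite, $\psi_{j,s}(1)=1$, and $T_{\psi_{j,0}}=F_{2^j}$.

Suppose $x\in E_{j,s,i}$ and $xg\notin E_{j,s,i}$. Then $|x|$ is within $|g|$ of one of the $2^s$ boundary radii. So (7.1) gives
$$1-\psi_{j,s}(g)\le C2^s(|g|/2^j)^\delta .$$
By Lemma 8,
$$\|T_{(1-\psi_{n,s})\psi_{k,s}}\|\le C2^{s-\delta(n-k)}\qquad(n>k\ge s).$$

Split the indices $j\ge s$ into residue classes modulo $\lceil(s+1)/\delta\rceil$. On each class, Theorem B applies with $\omega(l)=C2^{-l}$, where $C$ does not depend on $s$. For $s=0$ this shows that $(F_{2^j})$ has weak type $(1,1)$. For general $s$, (F2) shows that $(T_{\psi_{j,s}})_{j\ge s}$ has strong type $(q,q)$ with constant $C_q(s+1)$, for every $1<q<\infty$.

**Step 3: all radii.** We use a Rademacher–Menshov decomposition. Fix $1<q<p<\infty$ and put $\theta=1-q/p$.

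On positive elements $T_{\psi_{j,s,i}}$ is dominated by $T_{\psi_{j,s}}$. So the family $(T_{\psi_{j,s,i}})_{j,i}$ also has strong type $(q,q)$ with constant $C_q(s+1)$. By (7.1), each member has norm at most $C2^{-\delta s}$ on $M$. By complex interpolation, for $0\le f\in L_p$ there are $f_s\in L_p$ with
$$0\le T_{\psi_{j,s,i}}f\le f_s\quad\text{for all }j,i,\qquad\|f_s\|_p\le C_p(s+1)2^{-\delta\theta s}\|f\|_p .$$

Let $2^{j-1}<N\le2^j$. The binary expansion of $N$ writes $B_N$ as a disjoint union of sets $E^{(0)},\dots,E^{(j)}$, where each $E^{(s)}$ is empty or of the form $E_{j,s,i}$. By Cauchy–Schwarz, the corresponding rank-one operators on $\ell_2(\Gamma)$ satisfy
$$1_{B_N}\otimes1_{B_N}\le2\sum_s(s+1)^2\,1_{E^{(s)}}\otimes1_{E^{(s)}} .$$
Hence $2\sum_s(s+1)^2\varphi_{E^{(s)}}-\varphi_{B_N}$ is positive definite. Since $|B_{2^j}|\le C|B_N|$, it follows that
$$0\le F_Nf\le C\sum_{s\ge0}(s+1)^2f_s .$$
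The right side does not depend on $N$ and has $L_p$-norm at most $C_p\|f\|_p$. So $(F_N)$ has strong type $(p,p)$. The Banach principle gives both convergence statements. ∎
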